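\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{thm*}{Theorem}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\osc}{\operatorname{osc}}

\title{On the effective resistance in critical percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study critical site percolation on the triangular lattice as an electrical network. We prove that the resistance across a box of side $n$ grows faster than $n^{7/8}$. The previously known exponent was $3/4$, which counts pivotal sites; simulations give $0.983$. It follows that the incipient infinite cluster has spectral dimension less than $26/19$, to be compared with the Alexander--Orbach value $4/3$. The proof constructs a series-parallel network on a percolated random triangulation, where its moments can be computed, and carries the estimate over to the lattice by an inequality of KPZ type.
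\end{abstract}

\section{Introduction}

This paper gives an explicit lower bound for the exponent that governs electrical conduction, and hence random walk, on large critical percolation clusters in the plane.

A cluster carries two natural intrinsic metrics. The chemical distance is the least value of $\sum_e |I(e)|$ over unit flows $I$ joining two sets, and the effective resistance is the least value of $\sum_e I(e)^2$. In high dimensions large critical clusters resemble trees and the two are comparable. This is the basis of the proof by G. Kozma and A. Nachmias \cite{KN} of the Alexander--Orbach conjecture in that setting.

In the plane there are cycles at every scale, and neither metric has an evident exponent. M. Aizenman and A. Burchard \cite{AB} showed that the chemical distance exponent exceeds $1$. M. Damron, J. Hanson and P. Sosoe \cite{DHS1} answered a question of H. Kesten and Y. Zhang \cite{KZ} by showing that the shortest crossing of a box is much shorter than the lowest one, and later \cite{DHS2} gained a power of $n$. Recently I. \DJ ankovi\'c, M. Markering, J. Miller and Y. Yuan \cite{DMMY}, building on \cite{AMY,MY}, proved that both metrics have scaling limits on the triangular lattice. In particular, the resistance across a box of side $n$ is $n^{\beta+o(1)}$ for some $\beta$, and the incipient infinite cluster has spectral dimension
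\begin{equation}\label{eq:ds}
d_s=\frac{2D}{D+\beta},\qquad D=\frac{91}{48}.
\end{equation}
The bounds recorded in \cite{DMMY} are $3/4\le\beta\le 4/3$. The lower one is the observation, going back to A. Coniglio \cite{Con}, that the pivotal sites are resistors in series. As is pointed out in \cite{DMMY}, the planar Alexander--Orbach conjecture turns on improving it.

\begin{question}
How far above the pivotal exponent $3/4$ does $\beta$ lie?
\end{question}

Our main result, Theorem \ref{thm:main}, is the following.

\begin{thm*}
The resistance exponent satisfies $\beta>7/8$.
\end{thm*}

The upper bound on $d_s$ thus drops from $1.434$ to $1.369$, and the walk needs time at least $n^{2.77}$ to travel distance $n$. This is a quantitative form of Kesten's subdiffusivity theorem \cite{Kes}.

\subsection{Conjectures in the literature}

S. Alexander and R. Orbach \cite{AO} conjectured that $d_s=4/3$ in every dimension $d\geq2$. By \eqref{eq:ds}, in the plane this says $\beta=91/96=0.9479\ldots$. The simulations of P. Grassberger \cite{Gra} give $\beta=0.9826(8)$, so the conjecture is believed to be false. \emph{We do not disprove it.} Our bound covers a little over three fifths of the distance from $3/4$ to $91/96$.

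The conductivity of the slightly supercritical lattice is expected to vanish like $(p-p_c)^t$ with $t=4\beta/3$. The ``nodes and links'' picture \cite{SS,dG} predicts $t=1$, and J. T. Chayes and L. Chayes \cite{CC} proved the corresponding inequality. Under the scaling relation, which we neither use nor prove, our theorem reads $t>7/6$. The numerical value is $1.31$.

\subsection{Outline of the proof}

The stream function of a current is constant around each closed cluster. A lower bound on resistance is therefore a lower bound on conductance in a dual network, in which closed clusters are nodes and the places where two of them nearly touch are conductors. Direct contacts between two clusters give the exponent $3/4$. A third cluster touching both gives a further route, made of two contacts in series. Each of those contacts can be improved in the same way, and so on. As with the detours of \cite{DHS1,DHS2}, a gain is available at every scale. To turn it into a number we must deal with three difficulties.
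\begin{enumerate}
\item The gain depends on the joint law of the sizes of two contacts, which is not known on the lattice.
\item Series composition is concave, so fluctuations cause a loss at each generation.
\item An estimate obtained in another geometry must be transferred to the lattice, although resistance is not a topological quantity.
\end{enumerate}

For the first, we work on a random triangulation. There the contact between two clusters is a chain of independent polygons. We attach a Laplace variable to each cluster, a device familiar from matrix models. The intensity of clusters touching both sides of a chain then becomes a rational function of these variables (Section \ref{sec:span}). The enumeration uses the reef decomposition of \cite{BBG,CK,BCM}.

For the second, we propagate a mean and a second moment together (Section \ref{sec:cascade}). The outcome is that contacts resolved down to quantum distance $r$ have conductance at least about $r^{-p}$, with $p=31/26$. Direct contacts alone would give $p=1$.

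For the third, we use that the percolated triangulation converges to Liouville quantum gravity decorated by an \emph{independent} $\mathrm{CLE}_6$ \cite{GHS,HS}. A lattice current does not depend on the quantum geometry, so we may average over that geometry. The $p$-th moment of the quantum diameter of a box of side $\sigma$ is of order $\sigma^{5p/6-p^2/12}$, and this yields
\[
\beta\ \ge\ \frac{5p}{6}-\frac{p^2}{12}.
\]
The averaging is the first-moment half of the KPZ relation \cite{DS,GP}, applied here to the energy of a current.

\section{Notation and results}\label{sec:defs}

Let $\Lambda=(0,1)^2$ in the coordinates of the triangular lattice, and let $\Lambda_n$ be the part of the lattice of mesh $1/n$ in this rhombus. A \emph{box} is a square in these coordinates. Sites of $\Lambda_n$ are open or closed independently with probability $1/2$. Edges between open sites have unit conductance, and $R$ denotes effective resistance. The letters $c,C$ stand for positive constants that may change from line to line. We write $a\parallel b=ab/(a+b)$, with $0\parallel0=0$, and fix throughout
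\begin{equation}\label{eq:const}
g=\frac5{26},\qquad p=1+g,\qquad \zeta=\frac{5p}6-\frac{p^2}{12}=\frac{7099}{8112}>\frac78 .
\end{equation}

\subsection{The resistance exponent}

By \cite[Corollary 1.2]{DMMY} there are constants $\qq_n=n^{\beta+o(1)}$ such that, given an open left-right crossing of $\Lambda_n$, every quantile of the resistance between the two sides is of order $\qq_n$.

\begin{thm}\label{thm:main}
We have $\beta\ge\zeta$.
\end{thm}

Inserting this in \cite[Corollaries 1.2--1.4]{DMMY} gives the following.

\begin{cor}
Given an open left-right crossing of $\Lambda_n$, the resistance between the two sides exceeds $n^{7/8}$ with probability tending to $1$. On the incipient infinite cluster, almost surely $d_s<26/19$, and for all large $n$ the mean time for the walk to reach distance $n$ exceeds $n^{133/48}$.
\end{cor}

\subsection{Facts about the lattice}

\noindent\textbf{(L1)} By \cite[Theorem 1.1]{DMMY}, for each $k$ the cluster of $\Lambda_n$ with the $k$-th largest diameter, equipped with the metric $R/\qq_n$ and its embedding in the plane, converges in law to a compact metric space with a continuous map to the plane. By RSW, the number of clusters of diameter at least $\epsilon$ is tight. Hence for $\epsilon,\delta>0$ there are $M,M'$ such that, for large $n$, with probability at least $1-\delta$:
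\begin{itemize}
\item at most $M$ open or closed clusters have diameter at least $\epsilon$;
\item in each such open cluster $R(x,y)\le M\qq_n$, and $R(x,y)\ge\qq_n/M$ if $|x-y|\ge\epsilon$;
\item each such open cluster is covered by $M'$ sets of $R$-diameter at most $\qq_n/(16M)$.
\end{itemize}

\noindent\textbf{(L2)} Declare all sites outside $\Lambda_n$ open. The interfaces between open and closed sites converge in law to a nested $\mathrm{CLE}_6$ in $\Lambda$, denoted $\Gamma$ \cite{CN}. It has finitely many loops of diameter above any positive number. We couple the configurations so that the convergence is almost sure.

The half-plane three-arm exponent is $2$ \cite[Theorem 24]{Nol}. Together with the one-arm bound at the corners, this has the following standard consequence. Fix $\epsilon>0$. With probability tending to $1$ as $n\to\infty$ and then $\delta\to0$, every interface of diameter at least $\epsilon$ that comes within $\delta$ of $\partial\Lambda$ is the outer boundary of a closed cluster containing a boundary site of $\Lambda_n$, and no point of $\partial\Lambda$ is within $\delta$ of two such interfaces. In particular, distinct loops of $\Gamma$ do not meet on $\partial\Lambda$.

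\subsection{Triangulations and the quantum disk}

A \emph{polygon} of perimeter $\ell\ge2$ is a rooted loopless triangulation with a simple boundary of length $\ell$, whose boundary vertices are open and whose inner vertices are colored open or closed. A single edge counts as a polygon of perimeter $2$. A polygon $P$ with $v$ inner vertices has weight
\[
w(P)=27\cdot9^{-\ell}\,27^{-v}.
\]
By the classical enumeration (see \cite[Definition 1.1]{GHS}), the polygons of perimeter $\ell$ have total weight
\begin{equation}\label{eq:a}
a_\ell=\frac{3\cdot4^{1-\ell}(2\ell-4)!}{(\ell-2)!\,\ell!}=[x^\ell](1-x)^{3/2}\sim\frac{3}{4\sqrt\pi}\,\ell^{-5/2}.
\end{equation}
Normalizing $w$ gives the law $\PP_\ell$ of the critical site-percolated Boltzmann triangulation.

\medskip
\noindent\textbf{(Q1)} Let $\Phi$ be the field of a $\sqrt{8/3}$-quantum disk of unit perimeter, embedded in $\Lambda$ by fixing three typical boundary points. Take $\Phi$ independent of $\Gamma$ and of the lattice configurations. Let $d$ and $\mu$ be its metric and area measure; $d$ induces the Euclidean topology on $\overline\Lambda$.

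Under $\PP_\ell$, rescale graph distance by a constant times $\ell^{-1/2}$ and counting measure by a constant times $\ell^{-2}$. Then the polygon, with its boundary curve and its interfaces, converges in law to $(\overline\Lambda,d,\mu,\partial\Lambda,\Gamma)$ \cite{AHS,GHS,HS}; see \cite[Theorem 1.3]{GHS} and its precise version there. Thus in a suitable coupling all these spaces embed isometrically in one metric space, in which the spaces converge in Hausdorff distance, the measures weakly, and the boundary curves uniformly. The macroscopic interfaces converge uniformly, one by one, to the loops of $\Gamma$, as in \cite{BHS}. In particular distinct macroscopic interfaces have distinct limits.

\medskip
\noindent\textbf{(Q2)} On compact subsets of $\Lambda$, the law of $\Phi$ modulo an additive constant is absolutely continuous with respect to that of the whole-plane Gaussian free field \cite{DMS,AHS2}. The metric $d$ is locally a multiple of the Liouville metric of $\Phi$ \cite{GM}. Let $\mathcal K\subset\Lambda$ be compact. By \cite[Theorem 1.1]{AFS} and \cite[Theorem 1.7]{DFGPS}, for each $\eta>0$, almost surely,
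\begin{equation}\label{eq:vol}
\mu(B_d(x,r))\le r^{4-\eta},\qquad |x-y|^2\le d(x,y)\le|x-y|^{1/100}
\end{equation}
for all $x,y\in\mathcal K$ with $r$ and $|x-y|$ small enough. Balls $B_d$ are closed.

For a box $Q$, let $kQ$ be the concentric box $k$ times as large, and let $D(Q)$ be the $d$-diameter of $5Q$. For each $\delta>0$ there is an event $\mathcal A$ of probability at least $1-\delta$, independent of the percolation, such that
\begin{equation}\label{eq:mom}
\EE[D(Q)^p;\mathcal A]\le C\sigma^{\zeta}
\end{equation}
for all boxes $Q$ of small side $\sigma$ meeting $\mathcal K$. Indeed, for the free field normalized on the unit circle around $Q$, scaling bounds $D(Q)$ by $\sigma^{5/6}e^{\mathcal N/\sqrt6}X$. Here $\mathcal N$ is a centered Gaussian of variance $\log(1/\sigma)+O(1)$, and $X$ is independent of it, has a fixed law, and has all moments of order less than $6$ \cite[Theorem 1.8]{DFGPS}. One takes for $\mathcal A$ the event that the Radon--Nikodym derivative and the additive normalizations are bounded by a large constant.

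\section{Networks of loops}

Everything we need from triangulations is contained in the next statement.

\begin{prop}\label{prop:net}
There are $c_0,\epsilon_0>0$ and a compact set $\mathcal K\subset\Lambda$ such that, for each $\eta\in(0,1/10)$ and all small $r$, the following has probability at least $c_0$. There are distinct loops $F,G\in\Gamma$ that meet $\partial\Lambda$ and have Euclidean diameter at least $\epsilon_0$, and finitely many triples $(x_j,F_j,G_j)$ with $F_j,G_j\in\Gamma$ and $x_j\in F_j\cap G_j\cap\mathcal K$, such that:
\begin{enumerate}
\item for every $u:\Gamma\to\mathbb R$,
\[
\sum_j\big(u(F_j)-u(G_j)\big)^2\ge r^{-p+\eta}\big(u(F)-u(G)\big)^2;
\]
\item every $d$-ball of radius $r$ contains $x_j$ for at most $r^{-\eta}$ indices $j$;
\item no $F_j$ or $G_j$ is contained in a $d$-ball of radius $r$.
\end{enumerate}
\end{prop}

The proof occupies Sections \ref{sec:span}--\ref{sec:comb}. We first deduce the theorem.

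\section{Estimate for $\beta$}

\subsection{Conductance of annuli}

For a box $Q$ with $5Q\subset\Lambda$, let $\mathsf C(Q)$ be the least value of $\sum_e|\nabla f(e)|^2$, summed over open edges, among functions with $f=1$ on $2Q$ and $f=0$ outside $4Q$. Indices of $\qq$ are rounded up to integers.

\begin{lma}\label{lem:ann}
Let $Q$ have side $\sigma$ and let $J$ be a power of $2$. If $\sigma n/J$ is large enough, then
\[
\PP\big(\mathsf C(Q)>CJ^2/\qq_{5\sigma n/J}\big)\le Ce^{-cJ}.
\]
\end{lma}

\begin{proof}
We first show that $\qq_{5\sigma n}\mathsf C(Q)$ is tight, by a construction from the theory of resistance forms \cite{Kig}. Apply (L1) in $5Q$ and put $\rho=\qq_{5\sigma n}/M$. Consider an open cluster meeting both $2Q$ and the complement of $4Q$. Cover these two parts of it by at most $M'$ resistance balls each, of radius $\rho/16$, with centers $x_i$ in the first part and $y_j$ in the second.

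The voltage $f_{ij}$ equal to $1$ at $x_i$ and $0$ at $y_j$ has energy at most $1/\rho$. Since $|f(x)-f(y)|^2$ is at most $R(x,y)$ times the energy of $f$, we have $f_{ij}\ge3/4$ on the ball around $x_i$ and $f_{ij}\le1/4$ on the ball around $y_j$. The truncation to $[0,1]$ of $\max_i\min_j(2f_{ij}-1/2)$ is therefore admissible on this cluster, with energy at most $4M'^2/\rho$. There are at most $M$ such clusters, and on the others $f$ can be constant. This proves tightness.

Now tile $4Q\setminus2Q$ by boxes $Q'$ of side $\sigma/J$, and call $Q'$ good if $\mathsf C(Q')\le M''/\qq_{5\sigma n/J}$. Goodness has finite range of dependence, and its probability is as close to $1$ as we wish if $M''$ is large. By a Peierls argument, outside an event of probability $Ce^{-cJ}$, every path across $4Q\setminus2Q$ visits a good box $Q'$ and also leaves $4Q'$.

Give each open edge $e$ the length $\max|\nabla f_{Q'}(e)|$, where $f_{Q'}$ runs over the minimizers of the good boxes. Every open crossing of the annulus has length at least $1$. The distance from the complement of $4Q$, truncated at $1$, is then admissible for $\mathsf C(Q)$. Its energy is at most the sum of $\mathsf C(Q')$ over good boxes.
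\end{proof}

\subsection{Stream functions}

Let $K,K'$ be distinct closed clusters of $\Lambda_n$, each of diameter at least $\epsilon_0/2$ and containing a boundary site. They are separated by an open path in $\Lambda_n$ whose endpoints $x,y$ are boundary sites. This path has diameter at least $c\epsilon_0$.

Let $I$ be the unit current from $x$ to $y$ in $\Lambda_n$. Extend it to a divergence-free flow by two rays outside $\Lambda_n$. Let $u=u_{K,K'}$ be its stream function, that is, the function on faces whose increment across each edge $e$ is $I(e)$. Edges with a closed endpoint carry no current, so $u$ is constant along every interface. Its values on the outer boundaries of $K$ and $K'$ differ by $1$.

Suppose two interfaces cross the annulus $4Q\setminus2Q$, where $5Q\subset\Lambda$, and carry values $u_1<u_2$. For $u_1<t<u_2$, the edges separating $\{u>t\}$ from $\{u\le t\}$ are open. They contain a crossing of the annulus, since otherwise a dual circuit on which $\mathbf 1\{u>t\}$ is constant would meet both interfaces. So the sum of $|\nabla f|$ over these edges is at least $1$, where $f$ is the minimizer for $\mathsf C(Q)$. Integrating in $t$ and using Cauchy--Schwarz,
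\begin{equation}\label{eq:osc}
(u_2-u_1)^2\le\Big(\sum_e|I(e)||\nabla f(e)|\Big)^2\le\mathsf C(Q)\sum_{e\subset5Q}I(e)^2 .
\end{equation}
Let $\osc(Q)$ be the largest such difference $u_2-u_1$, over all pairs $K,K'$ and all pairs of crossing interfaces. It is $0$ if there are none. It depends only on the lattice configuration.

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that $\beta<b<\zeta$. Then $\qq_nn^{-b}\to0$, so there are infinitely many $n$ with
\begin{equation}\label{eq:rec}
\qq_m\ge(m/n)^b\qq_n\quad\text{for all }m\le n.
\end{equation}
We use only these $n$. Fix $0<\eta<(\zeta-b)/15$ and $\delta=c_0/10$. We take $r$ small and then $n$ large. Let $\mathcal Q$ be the set of dyadic boxes meeting $\mathcal K$ with side in $[r^{200},r^{1/3}]$.

Apply Lemma \ref{lem:ann} with $J$ of order $r^{-\eta}$, a union bound and \eqref{eq:rec}. With probability at least $1-\delta$, every $Q\in\mathcal Q$ of side $\sigma$ has $\mathsf C(Q)\le Cr^{-3\eta}\sigma^{-b}/\qq_n$. By (L1), with probability at least $1-\delta$ there are boundedly many pairs $K,K'$, and each of their currents has energy at most $C\qq_n$ in $\Lambda_n$. Boxes $5Q$ of a given size have bounded overlap. So \eqref{eq:osc} shows that, on an event $\mathcal G$ of probability at least $1-2\delta$ that is independent of $\Phi$,
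\[
\sum_{Q\in\mathcal Q\text{ of side }\sigma}\osc(Q)^2\le Cr^{-3\eta}\sigma^{-b}\quad\text{for every }\sigma.
\]
Write $\hat Q$ for the dyadic parent of $Q$, and set
\[
S=\sum_{Q\in\mathcal Q}\osc(Q)^2D(\hat Q)^p .
\]
By independence and \eqref{eq:mom},
\begin{equation}\label{eq:upper}
\EE[S;\mathcal G\cap\mathcal A]\le Cr^{-3\eta}\sum_\sigma\sigma^{\zeta-b}\le Cr^{-3\eta+(\zeta-b)/3}=o(r^{2\eta}).
\end{equation}

Now suppose that the event of Proposition \ref{prop:net} occurs. Let $Q_j$ be the largest dyadic box containing $x_j$, among those with side below a small fixed constant, such that $D(Q_j)\le r$. By \eqref{eq:vol}, outside an event of probability $\delta$, all $Q_j$ belong to $\mathcal Q$ and satisfy $D(\hat Q_j)>r$. By property 3, neither $F_j$ nor $G_j$ is contained in $5Q_j$.

We apply (L2). For large $n$, outside a further event of probability $\delta$, the interfaces approximating $F_j$ and $G_j$ cross $4Q_j\setminus2Q_j$ for every $j$. Also, those approximating $F$ and $G$ are the outer boundaries of a pair $K,K'$ as above. Give each of these loops the value of $u_{K,K'}$ on its approximating interface. By property 2, a given box equals $Q_j$ for at most $r^{-\eta}$ indices $j$. Property 1 then gives
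\[
r^{-p+\eta}\le\sum_j\osc(Q_j)^2\le r^{-\eta}r^{-p}S.
\]
Hence the event $\{S\ge r^{2\eta}\}\cap\mathcal G\cap\mathcal A$ has probability at least $c_0-5\delta=c_0/2$. For small $r$ this contradicts \eqref{eq:upper}. \qed

\section{Spanning clusters}\label{sec:span}

We now work on triangulations, with a large parameter $N$ that is always sent to infinity first.

\subsection{Islands and labels}

The \emph{hull} of a closed cluster $K$ in a polygon consists of the triangles with a vertex in $K$, together with the triangles that these separate from the outer face. Adjacency here is through edges. The hull and its complement are both connected, so the hull is bounded by a simple cycle, and this cycle is open. The hull is an \emph{island}: a polygon in which the triangles on the boundary edges have their third vertices in a single closed cluster. Conversely, an island glued into a polygon is the hull of that cluster. The outer interface of $K$ passes next to every boundary vertex of the hull.

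Give an island of perimeter $\lambda$ with $v$ inner vertices the weight $27\cdot3^{-\lambda}27^{-v}$. Let $\varphi_\lambda>0$ be the total weight of rooted islands of perimeter $\lambda\geq 2$. The next two lemmas are proved in Section \ref{sec:comb}.

\begin{lma}\label{lem:island}
As $\lambda\to\infty$, $\displaystyle\varphi_\lambda\sim\frac{3\sqrt3}{2\pi}\int_0^\infty z^4e^{-z^2\lambda}\,dz$.
\end{lma}

\begin{lma}\label{lem:glue}
Suppose a polygon $P$ contains hulls with disjoint interiors, each with at least two vertices on $\partial P$. The rest of $P$ splits into polygons, where an edge shared by two boundaries counts as a polygon of perimeter $2$. Then $w(P)$ is the product of the weights of these polygons and of the islands.
\end{lma}

Put $A=0.82<3\sqrt3/(2\pi)$ and fix $Z\geq 2$. By Lemma \ref{lem:island}, for large $N$ and every $\lambda\ge2$, the function
\[
z\mapsto AN^{-5/2}z^4e^{-z^2\lambda/N}/\varphi_\lambda
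\]
has integral at most $1$ over $[1,Z]$. Independently for each closed cluster, with $\lambda$ the perimeter of its hull, we assign a \emph{label} $z\in[1,Z]$ with this density, and no label with the remaining probability. From now on all polygons are labeled. The hull of a cluster is the same in any sub-polygon containing it, so labeling is compatible with cutting.

\subsection{Beads and chains}

A \emph{bead} is a polygon with two distinct marked boundary vertices, its left and right \emph{tips}. They divide the boundary into a top and a bottom, with $x\ge1$ and $y\ge1$ edges. By \eqref{eq:a}, $\sum_\ell(\ell-1)a_\ell=1$, so $w$ is a probability measure on beads. For $s,t>0$ define
\[
\nu_{s,t}=e^{-(s^2x+t^2y)/N}\,w,
\]
and write $|\nu_{s,t}|$ for its mass. A \emph{chain of type} $(s,t)$ is a random sequence $(b_1,\dots,b_k)$ of beads, $k\ge0$, with law $(1-|\nu_{s,t}|)\prod_i\nu_{s,t}(db_i)$. Thus $k$ is geometric and the beads are i.i.d.

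Let
\begin{gather*}
h(s,t)=\frac{s^2+st+t^2}{s+t},\qquad
\tau(s,t,z)=\frac{st+tz+zs}{(s+t)(t+z)(z+s)},\\
\chi(z_1,z_2,z_3,z_4)=\frac{\sum_{i<j<k}z_iz_jz_k}{\prod_{i<j}(z_i+z_j)} .
\end{gather*}
Up to sign, these are the first three divided differences of $x^{3/2}$ at the squares of the arguments. Note that $\max(s,t)\le h(s,t)\le\frac32\max(s,t)$ and $h(s,t)\ge\frac34(s+t)$.

By \eqref{eq:a}, $a_\ell\sim\pi^{-1}\int_0^\infty\xi^{3/2}e^{-\xi\ell}d\xi$. Riemann sums and partial fractions therefore give
\begin{equation}\label{eq:asym}
\begin{gathered}
1-|\nu_{s,t}|\sim N^{-1/2}h(s,t),\\
\sum_{x_1,\dots,x_k\ge1}a_{x_1+\dots+x_k}e^{-\sum z_i^2x_i/N}\sim
\begin{cases}N^{1/2}\tau(z_1,z_2,z_3),&k=3,\\ N^{3/2}\chi(z_1,z_2,z_3,z_4),&k=4.\end{cases}
\end{gathered}
\end{equation}
These hold uniformly for arguments in compact subsets of $(0,\infty)$.

The following elementary inequalities are checked in Section \ref{sec:comb}.

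\begin{lma}\label{lem:ineq}
Write $h=h(s,t)$, $h_1=h(s,z)$ and $h_2=h(t,z)$. Then $\tau(s,t,z)\le1/(z+h)$, and
\begin{equation}\label{eq:neck}
\chi(s,t,z,z')+\frac{\tau(s,z,z')\tau(t,z,z')}{h(z,z')}\le\frac{\tau(s,t,z)\tau(s,t,z')}{h(z,z')}\Big(1+\frac h{z+z'}\Big).
\end{equation}
For $z\ge h$,
\begin{equation}\label{eq:kernel}
\frac{z^4\tau(s,t,z)^2}{h_1h_2\,(h_1^{1+g}+h_2^{1+g})}\ge\frac12z^{-1-g}\Big(1-\frac hz\Big)^2 .
\end{equation}
\end{lma}

\subsection{Intensities}

A closed cluster in a bead is \emph{spanning} if its hull contains a vertex of the top and a vertex of the bottom, but neither tip. The rest of the bead then consists of an upper sequence of beads between the top and the hull, a lower sequence between the hull and the bottom, and two three-sided polygons, one at each tip. We call the two sequences the \emph{chains} of the cluster.

The hull of one spanning cluster cannot lie inside that of another. Indeed, it divides the bead in two, the triangles meeting the other cluster all lie on one side, and it is connected to the outer face through the other side. So the hulls of spanning clusters have disjoint interiors and are ordered from left to right.

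In the next lemma, ``intensity'' means the density, in the labels, of the integral of the number of clusters or pairs against $\sqrt N\nu_{s,t}$. The laws of the chains are taken under the corresponding counting measure, given the labels.

\begin{lma}\label{lem:int}
The following hold as $N\to\infty$, uniformly for $z,z'\in[1,Z]$ and for $s,t$ in compact subsets of $(0,\infty)$.
\begin{enumerate}
\item Spanning clusters with label $z$ have intensity
\[
\iota_N(z)\sim\iota(z):=\frac{Az^4\tau(s,t,z)^2}{h(s,z)h(t,z)}\le A.
\]
Their two chains are independent, of types $(s,z)$ and $(z,t)$.
\item Pairs of spanning clusters, with label $z$ on the left and $z'$ on the right, have intensity at most
\[
(1+o(1))\,\frac{\iota(z)\iota(z')}{h(z,z')}\Big(1+\frac{h(s,t)}{z+z'}\Big).
\]
Their four chains are independent, of the types given in part 1.
\item Among these, the pairs whose hulls meet, but not on the boundary of the bead, have an intensity converging to a positive continuous function. Between the two hulls lies a fifth chain, of type $(z,z')$, independent of the other four.
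\end{enumerate}
\end{lma}

\begin{proof}
Root the hull at its leftmost vertex on the top. The decomposition above is then a bijection, since gluing arbitrary pieces along their simple boundaries gives a loopless polygon with the prescribed hull. Weights multiply by Lemma \ref{lem:glue}.

Summing over islands of perimeter $\lambda$ with label $z$ gives $AN^{-5/2}z^4e^{-z^2\lambda/N}$. We distribute the exponential over the boundary edges of the hull, that is, over the adjacent pieces. The sum then factorizes. By \eqref{eq:asym}, each three-sided piece contributes $\sqrt N\tau(s,t,z)$ asymptotically. The chains contribute $\sqrt N/h(s,z)$ and $\sqrt N/h(t,z)$. With the prefactor $\sqrt N$, the powers of $N$ cancel. This proves part 1.

For a pair, the only new feature is the region between the hulls. If the hulls are disjoint, it is a four-sided polygon and contributes $N^{3/2}\chi(s,t,z,z')$. If they meet, it consists of a three-sided polygon, a chain, and another three-sided polygon, and contributes
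\[
N^{3/2}\tau(s,z,z')\tau(t,z,z')/h(z,z').
\]
If they meet on the boundary of the bead, a three-sided piece is absent and the contribution is $O(N)$. This proves part 3, and part 2 follows from \eqref{eq:neck}.
\end{proof}

\section{The cascade}\label{sec:cascade}

Fix $\eta\in(0,1/10)$. Let $r$ be small and set $Z=r^{-1+2\eta}$.

\subsection{Cells and conductances}

A \emph{cell} is a bead with perimeter in $[r^2N,2r^2N]$, at least $c_1r^4N^2$ inner vertices, and graph diameter at most $r\sqrt N/c_1$. By (Q1), we can fix $c_1>0$ so that the last two conditions have probability at least $1/2$ given the perimeter. Then \eqref{eq:a} gives
\begin{equation}\label{eq:cell}
\sqrt N\nu_{s,t}(\text{cells})\ge c/r\qquad(s,t\in[1,Z]).
\end{equation}
A chain is \emph{rich} if at least $r^{-\eta}$ of its beads are cells. The number of cells in a chain of type $(s,t)\in[1,Z]^2$ is geometric, with mean at least $c/(rZ)=cr^{-2\eta}$. So the chain fails to be rich with probability at most $Cr^\eta$.

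For $s,t\in[1,Z]$ we define a function $Y_{s,t}\ge0$ on beads. Write $h=h(s,t)$. A spanning cluster is \emph{selected} if its label lies in $[1.01h,Z]$. A cell with no selected cluster is a \emph{leaf}. For a selected cluster $K$ with label $z$, let $X_K$ be the sum of $Y_{s,z}$ over its upper chain and $X_K'$ the sum of $Y_{z,t}$ over its lower chain. Put
\begin{gather}
V_K=(X_K\parallel X_K')\,\mathbf 1\{\text{both chains are rich}\},\nonumber\\
Y_{s,t}=\omega\,\mathbf 1\{\text{leaf}\}+\sum_{K\text{ selected}}\theta(z_K)V_K .\label{eq:Y}
\end{gather}
The coefficients $\omega$ and $\theta(\cdot)$ are deterministic and may depend on $s,t,r,N$. Since $h(s,z)$ and $h(z,t)$ are at least $z\ge1.01h$, this is a downward induction on $h$ with finitely many rounds.

\begin{prop}\label{prop:mom}
Let $\kappa=0.075$. For small $r$ and large $N$, one can choose $0\le\theta\le1$ and $0\le\omega\le CrZ^{-g}$ so that, for all $s,t\in[1,Z]$,
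\begin{equation}\label{eq:moments}
\sqrt N\int Y_{s,t}\,d\nu_{s,t}=h(s,t)^{-g},\qquad
\sqrt N\int Y_{s,t}^2\,d\nu_{s,t}\le\kappa\,h(s,t)^{-1-2g}.
\end{equation}
\end{prop}

\subsection{Proof of Proposition \ref{prop:mom}}

Assume \eqref{eq:moments} for all types that occur on the right side of \eqref{eq:Y}. Here $o(1)$ denotes a quantity that tends to $0$, uniformly in the types, as $N\to\infty$ and then $r\to0$.

\paragraph{Two chains in series.}
Fix $z\in[1.01h,Z]$, and put $m_1=h(s,z)^{-1-g}$ and $m_2=h(t,z)^{-1-g}$. These are at most $z^{-1-g}$, and their ratio lies in $[1/2,2]$. Let $X,X',V$ be formed as above from independent chains of types $(s,z)$ and $(z,t)$.

Let $M,M'$ be the conditional means of $X,X'$ given the numbers of beads. Under this conditioning $X$ is an i.i.d. sum. By \eqref{eq:moments}, its size-biased version therefore has mean at most $M+\kappa m_1$, and similarly for $X'$. Size-biasing both variables and applying Jensen's inequality to $1/x$,
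\[
\EE[X\parallel X']\ge\EE\,\frac{MM'}{M+M'+\kappa(m_1+m_2)}.
\]
By \eqref{eq:asym} and \eqref{eq:moments}, $(M/m_1,M'/m_2)$ converges in law, with its moments, to a pair $(E,E')$ of independent standard exponentials.

Let $W=E\parallel E'$. Since $E/(E+E')$ is uniform and independent of $E+E'$,
\[
\EE W=\tfrac13,\qquad \EE\frac{WE}{E+E'}=\EE\frac{W}{E+E'}=\tfrac16 .
\]
With $\Delta=\big(m_1E+m_2E'+\kappa(m_1+m_2)\big)/(E+E')$, Cauchy--Schwarz gives
\[
m_1m_2\,\EE\frac W\Delta\ge m_1m_2\frac{(\EE W)^2}{\EE[W\Delta]}=\frac{2}{3(1+\kappa)}\,(m_1\parallel m_2).
\]
The left side is the limit of our lower bound for $\EE[X\parallel X']$.

Next, $(X\parallel X')^2\le XX'/4$, whose mean is $(1+o(1))m_1m_2/4$. By Cauchy--Schwarz, requiring both chains to be rich lowers the mean of $X\parallel X'$ by at most $Cr^{\eta/2}\sqrt{m_1m_2}$. We conclude that
\begin{equation}\label{eq:V}
\EE V\ge\frac{2-o(1)}{3(1+\kappa)}\,(m_1\parallel m_2),\qquad
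\frac{\EE V^2}{\EE V}\le\Big(\frac34+o(1)\Big)(1+\kappa)z^{-1-g}.
\end{equation}

\paragraph{The mean.}
Let $B(a)=\int_1^\infty z^{-1-a}(1-1/z)^2dz=2/\big(a(a+1)(a+2)\big)$, so that $1/B(g)=8835/35152$. Define
\[
f(z)=\frac{1.01^g}{B(g)}\,z^{-1-g}\Big(1-\frac{1.01h}z\Big)_+^2 .
\]
Then $\int f=h^{-g}$ and $f(z)\le0.252\,z^{-1-g}(1-h/z)^2$. On the other hand, $A/(3(1+\kappa))>0.254$. So Lemma \ref{lem:int}, \eqref{eq:V} and \eqref{eq:kernel} give
\[
\iota_N(z)\,\EE V\ge(0.254-o(1))\,z^{-1-g}(1-h/z)^2\ge f(z).
\]
We may therefore choose $\theta(z)\in[0,1]$ with $\theta(z)\iota_N(z)\EE V=f(z)$. The selected clusters then contribute $\int_0^Zf$ to the first integral in \eqref{eq:moments}.

The remainder is $\int_Z^\infty f\le2Z^{-g}$. By \eqref{eq:cell} and the bound $\iota\le A$, the leaves have $\sqrt N\nu_{s,t}$-measure at least $c/r-Z\ge c/(2r)$. Some $\omega\le CrZ^{-g}$ thus supplies exactly this remainder.

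\paragraph{The second moment.}
Put $M_a=h^{g+a}\int z^{-a}f(z)\,dz$, so that $M_a\le B(g+a)/B(g)$. Explicitly,
\[
M_{1/2}\le\frac{8835}{55440}<0.1594,\qquad M_1\le\frac5{83}<0.0603,\qquad M_{1+g}\le\frac{8835}{196416}<0.045 .
\]
We expand the square of \eqref{eq:Y} and measure each term in units of $h^{-1-2g}$. There is no cross term between leaves and selected clusters.

The leaves contribute at most $2\omega Z^{-g}h^{1+2g}\le CrZ=o(1)$.

By \eqref{eq:V} and $\theta\le1$, the diagonal terms contribute at most
\[
\big(\tfrac34+o(1)\big)(1+\kappa)M_{1+g}\le0.0363+o(1).
\]

For the off-diagonal terms we use part 2 of Lemma \ref{lem:int}. Since $h(z,z')\ge\frac34(z+z')$ and $z+z'\ge2\sqrt{zz'}$,
\[
\frac1{h(z,z')}\Big(1+\frac h{z+z'}\Big)\le\frac2{3\sqrt{zz'}}+\frac h{3zz'} .
\]
The variables $V_K$ of the two clusters are independent, and each pair appears twice in the square. These terms thus contribute at most
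\[
(2+o(1))\big(\tfrac23M_{1/2}^2+\tfrac13M_1^2\big)\le0.0364+o(1).
\]
The total is at most $0.0727+o(1)<\kappa$, which completes the induction. \qed

\subsection{The associated network}

To a bead and a type we associate a network with two terminals, \emph{top} and \emph{bottom}. For a leaf it is a single edge between the terminals. Otherwise, for each selected cluster $K$ with two rich chains, we add a node $K$. We then insert the networks of the beads of its upper chain between \emph{top} and $K$, and those of its lower chain between $K$ and \emph{bottom}.

The edges correspond to cells with disjoint interiors. If an endpoint of an edge is a cluster, the tips of that cell lie on the boundary of its hull. Every node other than the terminals has a rich chain along its hull, inside the bead. By the series and parallel laws, the bounds on $\theta$ and $\omega$, and induction, every function $u$ on the nodes satisfies
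\begin{equation}\label{eq:energy}
CrZ^{-g}\sum_{\text{edges }e}|\nabla u(e)|^2\ge Y_{s,t}\cdot\big(u(\text{top})-u(\text{bottom})\big)^2 .
\end{equation}
The constant $C$ is the one in Proposition \ref{prop:mom}.

\section{Proof of Proposition \ref{prop:net}}

We place the cascade between two large clusters. We start it in a bead of small diameter, so that it stays away from the boundary.

\subsection{Small beads with large conductance}

\begin{lma}\label{lem:good}
For every $\rho>0$ there are $H\ge2$ and $y>0$ with the following property. Call a bead \emph{good} if its diameter is at most $\rho\sqrt N$ and $Y_{H,H}\ge y$. Then $\sqrt N\nu_{H,H}(\text{good})\ge100$ for all small $r$ and large $N$.
\end{lma}

\begin{proof}
Write $h=h(H,H)=3H/2$ and $\bar\nu=\sqrt N\nu_{H,H}$, and take $r$ so small that $Z\ge2h$. Let $\mathcal B$ be the set of beads having a spanning cluster with label in $[h,2h]$. By Lemma \ref{lem:int}, $\bar\nu(\mathcal B)\le h$. By the choice of $\theta$,
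\[
\int_{\mathcal B}Y_{H,H}\,d\bar\nu\ge\int_h^{2h}f=c_2h^{-g},
\]
where $c_2>0$ is an absolute constant.

Let $\mathcal B'$ consist of the beads in $\mathcal B$ with diameter greater than $L\sqrt N/H$. We claim that $\bar\nu(\mathcal B')\le\delta h$ for any given $\delta>0$, once $L$ is large, independently of $H$. Fix $\epsilon\in(0,1)$ and split according to the perimeter $\ell$.
\begin{itemize}
\item If $\ell\le\epsilon N/H^2$, then $\nu_{H,H}\le e\,\nu_{s,s}$ with $s=H/\sqrt\epsilon$. For this type $\iota(z)\le z^4/s^4$, so these beads contribute at most $C\epsilon^2h$.
\item Beads with $\ell\ge N/(\epsilon H^2)$ contribute at most $C\sqrt\epsilon\,h$, by \eqref{eq:a}.
\item The remaining beads have mass at most $Ch/\sqrt\epsilon$. By the tightness of $\operatorname{diam}/\sqrt\ell$ under $\PP_\ell$, the fraction of them with diameter greater than $L\sqrt N/H$ tends to $0$ as $L\to\infty$.
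\end{itemize}
Choosing $\epsilon$ and then $L$ proves the claim.

Take $y=c_2h^{-1-g}/4$, choose $\delta$ with $\sqrt{\kappa\delta}\le c_2/4$, and let $H\ge L/\rho$. A bead in $\mathcal B$ either has $Y_{H,H}<y$, or lies in $\mathcal B'$, or is good. By \eqref{eq:moments} and Cauchy--Schwarz,
\[
c_2h^{-g}\le yh+\sqrt{\kappa h^{-1-2g}}\,\Big(\sqrt{\delta h}+\sqrt{\bar\nu(\text{good})}\Big).
\]
So $\bar\nu(\text{good})\ge c_2^2h/(4\kappa)$, which is at least $100$ for large $H$.
\end{proof}

\subsection{Two clusters attached to the boundary}

Under $\sqrt N\nu_{1,1}$, consider the pairs $(K,K')$ of part 3 of Lemma \ref{lem:int} with labels $z,z'\in[1,2]$. Their total intensity converges to a positive constant. We impose three further conditions.
\begin{enumerate}
\item \emph{The upper chain of each cluster covers at least $\epsilon N$ edges of the top.} By \eqref{eq:asym}, this number of edges, divided by $N$, has limiting Laplace transform $\xi\mapsto h(1,z)/h(\sqrt{1+\xi},z)$, which vanishes at infinity. So for small $\epsilon$ each cluster fails the condition with probability at most $1/10$.
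\item \emph{The chain between $K$ and $K'$ contains a good bead.} Since $\nu_{z,z'}\ge\nu_{H,H}$ and $h(z,z')\le3$, Lemma \ref{lem:good} shows that this fails with probability at most $(1-|\nu_{z,z'}|)/\nu_{z,z'}(\text{good})\le1/10$.
\item \emph{The perimeter $\ell$ is at most $N/\epsilon$.} The integral of $e^{3\ell/(4N)}$ over our pairs is their intensity under $\sqrt N\nu_{1/2,1/2}$, which is bounded. So for small $\epsilon$ this condition removes at most a tenth of the intensity.
\end{enumerate}
Fix such an $\epsilon$. A bead contains at most $\epsilon^{-4}$ pairs satisfying conditions 1 and 3, and $\sqrt N\nu_{1,1}(\ell\ge\epsilon N)$ is bounded. It follows that there is $c_3>0$, \emph{independent of $\rho$, $\eta$ and $r$}, with this property. For small $r$ and large $N$, there are a perimeter $\ell_N\in[\epsilon N,N/\epsilon]$ and a choice of tips for which such a pair exists with $\PP_{\ell_N}$-probability at least $c_3$.

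\subsection{Passage to the limit}

Let $\delta=c_3/10$. We choose the remaining constants in order, each time discarding an event of probability at most $\delta$ in the continuum.

First choose $\epsilon_0$ so that any two points cutting $\partial\Lambda$ into arcs of quantum length at least $\epsilon^2$ are at Euclidean distance at least $\epsilon_0$.

By (L2), the set of points lying on two distinct loops of diameter at least $\epsilon_0$ is a compact subset of $\Lambda$. Choose $\rho'>0$ and a compact $\mathcal K\subset\Lambda$ containing its closed $\rho'$-neighborhood in the metric $d$. Choose $\rho$ so that graph distance $\rho\sqrt N$ becomes at most $\rho'$ under the rescaling in (Q1), for all $\ell_N\geq\epsilon N$. This fixes $H$ and $y$.

Finally, given $\eta$, choose $r_0$ so that $\mu(B_d(x,t))\le t^{4-\eta/2}$ for all $x\in\mathcal K$ and $t\le r_0$.

Fix a small $r$ and couple the polygons of perimeter $\ell_N$ as in (Q1). With probability at least $c_3-3\delta$, none of the discarded events occurs and a pair $(K,K')$ exists for infinitely many $N$. We work on this event, along such $N$.

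The outer interfaces of $K$ and $K'$ are macroscopic by condition 1. Along a subsequence they converge to distinct loops $F,G\in\Gamma$, which meet $\partial\Lambda$ and have diameter at least $\epsilon_0$. The good bead has a tip on both hulls, so all limit points of its vertices lie in $\mathcal K$.

Take the network of the good bead, of type $(H,H)$, with terminals $K$ and $K'$. After rescaling, a cell has mass at least $cr^4$ and diameter at most $Cr$. The cells of the network have disjoint interiors, so their number stays bounded as $N\to\infty$. Along a further subsequence, the network is a fixed graph and the left tip of its $j$-th cell converges to a point $x_j\in\mathcal K$.

Consider any family of cells in the good bead with disjoint interiors. If $k$ of their limiting tips lie in a $d$-ball of radius $r$, then the cells lie asymptotically in a ball of radius $Cr$ centered in $\mathcal K$. Hence $kcr^4\le(Cr)^{4-\eta/2}$, and so
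\begin{equation}\label{eq:mult}
k<r^{-\eta}
\end{equation}
for small $r$. Applied to the cells of the network, this is property 2.

Now apply \eqref{eq:mult} to $\lceil r^{-\eta}\rceil$ cells of the rich chain of a non-terminal node. Their tips are next to the outer interface of that cluster. This interface is therefore macroscopic, and along a subsequence it converges to a loop of $\Gamma$ that is contained in no $d$-ball of radius $r$. The same holds for $F$ and $G$ when $r$ is small. Let $F_j,G_j$ be the loops obtained from the two endpoints of the $j$-th edge. Then $x_j\in F_j\cap G_j$, and property 3 holds.

Finally, a function on $\Gamma$ induces a function on the nodes. By \eqref{eq:energy},
\[
\sum_j\big(u(F_j)-u(G_j)\big)^2\ge cy\,r^{-1}Z^{g}\big(u(F)-u(G)\big)^2 .
\]
Since $r^{-1}Z^g=r^{-p+2g\eta}$ and $2g<1$, property 1 holds for small $r$. This proves the proposition with $c_0=c_3/2$. \qed

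\section{Lemmas of a combinatorial nature}\label{sec:comb}

\subsection{Proof of Lemma \ref{lem:island}}

Consider loopless triangulations with a general, not necessarily simple, boundary of one prescribed color, rooted at a boundary corner. Give weight $1/27$ to each colored vertex other than the root vertex. Let $T_j$ be the total weight of those with boundary length $j$, with $T_0=1$. Put $T(\xi)=\sum_jT_j\xi^j$ and $U=\xi T/3$.

Such a map is a sequence of polygons attached at the root vertex, with a map of the same kind attached at each of their other boundary vertices. By the definition of $w$, a polygon of perimeter $\ell$ with its attachments has generating function $a_\ell U^\ell/T$. Thus
\[
T=1+\sum_\ell a_\ell U^\ell=\tfrac32U+(1-U)^{3/2},\qquad\text{so}\qquad U=\frac\xi2\Big(U+\frac23(1-U)^{3/2}\Big).
\]
Hence $U(\xi)=\EE(\xi/2)^\Pi$, where $\Pi$ is the total progeny of the critical branching process with offspring generating function $x+\frac23(1-x)^{3/2}$. The last equation gives $1-\EE x^\Pi\sim(\frac32(1-x))^{2/3}$ as $x\uparrow1$. The hitting time formula and the local limit theorem for stable laws then give
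\[
\PP(\Pi=k)\sim c_*k^{-5/3},\qquad c_*=\frac{(2/3)(3/2)^{2/3}}{\Gamma(1/3)} .
\]
Also, $T_j=3\cdot2^{-j-1}\PP(\Pi=j+1)$.

In an island of perimeter $\lambda$, follow the outer interface of the distinguished closed cluster, starting from the triangle on the root edge. It crosses $k$ triangles with two open vertices and $j$ triangles with two closed vertices, in one of $\binom{k+j-1}{j}$ orders. This ring is the reef of \cite{BCM}.

Inside the ring is a map with closed boundary of length $j$. Such maps have total weight $T_j/27$, counting the root vertex. Outside the ring are the $\lambda$ boundary edges of the island and, at each boundary vertex, a map with open boundary. These maps are disjoint, because an open path through the interior between two boundary vertices would separate the closed cluster. Any choice of these data gives an island, and no loop edge is created. Therefore
\[
\varphi_\lambda=\sum_{k,j}\binom{k+j-1}{j}T_j\,[\xi^k]U(\xi)^\lambda=\EE\,\psi(S_\lambda),
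\]
where $S_\lambda$ is a sum of $\lambda$ independent copies of $\Pi$ and
\[
\psi(k)=\frac32\sum_j\binom{k+j-1}{j}2^{-k-j}\,\PP(\Pi=j+1).
\]
The negative binomial weights in $\psi(k)$ are exponentially concentrated on $j=(1+o(1))k$. So $\psi(k)\sim\frac32c_*k^{-5/3}$.

The variables $\lambda^{-3/2}S_\lambda$ converge in law to $S$, where $\EE e^{-xS}=\exp(-(3x/2)^{2/3})$. Their negative moments converge too, since
\[
\PP(S_\lambda\le t\lambda^{3/2})\le\PP(\Pi\le t\lambda^{3/2})^\lambda\le e^{-ct^{-2/3}}.
\]
Finally,
\[
\EE S^{-5/3}=\frac1{\Gamma(5/3)}\int_0^\infty x^{2/3}e^{-(3x/2)^{2/3}}dx=\Big(\frac23\Big)^{2/3}\frac{\Gamma(5/2)}{\Gamma(5/3)} .
\]
Using $\Gamma(1/3)\Gamma(2/3)=2\pi/\sqrt3$, we obtain
\[
\varphi_\lambda\sim\frac32c_*\,\EE[S^{-5/3}]\,\lambda^{-5/2}=\frac{3\sqrt3}{4\pi}\,\Gamma(5/2)\,\lambda^{-5/2}.
\]
This is the assertion, because $\int_0^\infty z^4e^{-z^2\lambda}dz=\frac12\Gamma(5/2)\lambda^{-5/2}$. \qed

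\subsection{Proof of Lemma \ref{lem:glue}}

Let $P$ have perimeter $\ell$, and suppose there are $i$ hulls, of total perimeter $\lambda$. Form the plane graph consisting of $\partial P$ and the hull boundaries, with shared edges doubled. It is $2$-connected, so its faces have simple boundaries. Let $j$ be the number of bounded faces that are not hulls. Their total perimeter is $\ell+\lambda$.

Let $v$ be the number of vertices of this graph that are not on $\partial P$. Euler's formula gives $v=\lambda-i-j+1$. All other inner vertices of $P$ are inner vertices of exactly one piece, and they carry the same factor on both sides of the claimed identity. What remains to be checked is
\[
27\cdot9^{-\ell}27^{-v}=27^j9^{-\ell-\lambda}\cdot27^i3^{-\lambda},
\]
and this is the formula for $v$. \qed

\subsection{Proof of Lemma \ref{lem:ineq}}

Put $q=st/(s+t)$, so that $h=s+t-q$, $q\le h/3$ and $s^2+t^2\le h^2$. Expanding gives
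\begin{equation}\label{eq:tau}
(z+h)\,\tau(s,t,z)=1-\frac{q^2}{(z+s)(z+t)},
\end{equation}
which proves the first assertion.

Let $S=z+z'$, $P=zz'$ and $\Delta=(s+z)(s+z')(t+z)(t+z')$. Then
\begin{gather*}
\Delta\,\chi(s,t,z,z')=q+P/S,\qquad h(z,z')=S-P/S,\\
\Delta\,\tau(s,z,z')\tau(t,z,z')=(s+P/S)(t+P/S),\\
\Delta\,\tau(s,t,z)\tau(s,t,z')=P+qS+q^2 .
\end{gather*}
Since $st=q^2+qh$, the left side of \eqref{eq:neck}, multiplied by $\Delta\,h(z,z')$, equals
\[
(P+qS+q^2)+\frac hS(P+qS).
\]
This proves \eqref{eq:neck}.

For \eqref{eq:kernel}, homogeneity lets us take $h=1$. Put $x=1/z\le1$. By \eqref{eq:tau},
\[
z\,\tau(s,t,z)\ge\frac{1-x^2/9}{1+x}.
\]
Since $h(s,z)=z+s^2/(s+z)$, the mean $\bar h=(h_1+h_2)/2$ is at most $z(1+x^2/2)$. Write $h_{1,2}=\bar h(1\pm\delta)$. Comparing the power means of orders $1+g$ and $2$,
\[
h_1h_2(h_1^{1+g}+h_2^{1+g})\le2\bar h^{3+g}(1-\delta^2)(1+\delta^2)\le2\bar h^{3+g}.
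\]
The left side of \eqref{eq:kernel} is therefore at least
\[
\frac12z^{-1-g}\left(\frac{1-x^2/9}{(1+x)(1+x^2/2)^{(3+g)/2}}\right)^2 .
\]
The fraction is at least $1-x$, because $(3+g)/2\le8/5$ and
\[
(1-x^2)(1+x^2/2)^{8/5}\le e^{-x^2/5}\le1-x^2/9\qquad(0\le x\le1).
\]
This proves \eqref{eq:kernel}. \qed

\end{document}
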